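\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\baselineskip=17pt

\title[Unconditional sign changes in prime number races]{Unconditional sign changes in prime number races to every modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known theorems on changes of lead in prime number races to a general modulus $q$ assume that certain Dirichlet $L$-functions have no real zeros to the right of $1/2$. We prove, with no hypothesis on zeros, that $\pi(x;q,a)-\pi(x;q,b)$ changes sign infinitely often whenever $a$ and $b$ are distinct classes with $ab\equiv 1 \bmod q$. There are $\gg_{q,\epsilon}\log X$ sign changes in $[X,X^{1+\epsilon}]$ for all large $X$, and the oscillations exceed an explicit multiple of $\sqrt{x}/\log x$. This solves three problems of Knapowski and Tur\'an for these races, and shows that for every $q\geq 3$ the Shanks--R\'enyi race modulo $q$ never settles into a fixed order. The condition $ab\equiv 1$ is best possible, in the sense that every other two-way race would acquire a permanent winner from one suitably placed real zero. Finally, we prove the same oscillation theorem for the race between a conjugacy class and its inverse in any Galois extension of $\mathbb{Q}$.
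\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Let $\pi(x;q,a)$ be the number of primes $p\leq x$ with $p\equiv a \bmod q$. Littlewood \cite{Li} showed in 1914 that neither of the two reduced classes modulo $4$ stays ahead of the other forever, and likewise modulo $3$. In 1962 S. Knapowski and P. Tur\'an \cite{KT} began a systematic study of the differences
$$\pi(x;q,a)-\pi(x;q,b)$$
for distinct reduced classes $a,b$ to an arbitrary modulus $q$. In the arrangement of K. Ford and S. Konyagin \cite[Section 1]{FK2}, their first three problems are to show that this difference changes sign infinitely often, that it oscillates by at least $x^{1/2-\epsilon}$ in both directions, and that these oscillations can be localized and counted. The race problem of Shanks and R\'enyi asks, more generally, which orderings of the $\phi(q)$ functions $\pi(x;q,a)$ occur for arbitrarily large $x$.

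M. Rubinstein and P. Sarnak \cite{RS} proved that all orderings occur, assuming the Generalized Riemann Hypothesis and the linear independence of the ordinates of the zeros. For two competitors one can often manage with \emph{Haselgrove's condition}, which says that no $L$-function modulo $q$ vanishes on the segment $(0,1)$. Under this condition there are infinitely many sign changes if $a$ or $b$ equals $1$ (Knapowski and Tur\'an \cite{KT}), and also if $a$ and $b$ are both squares or both non-squares (I. K\'atai \cite{Kat}; see also H. Stark \cite{St}). Haselgrove's condition has been checked by computer, for $q\leq 72$ by R. Rumely \cite{Ru} and for $q\leq 400000$ by D. Platt \cite{Pl}, and J. Sneed \cite{Sn} has dealt with all pairs $a,b$ for $q\leq 100$. However, the condition is known for only finitely many moduli.

The difficulty is that a real zero $\beta>1/2$ produces a term of order $x^{\beta}/\log x$ which does not oscillate. For this reason it has been thought that progress on any of these problems, for a general modulus, requires information about the location of the zeros (see \cite[Section 3.1]{FK2}). To our knowledge even the weakest form of the race problem has remained open: it has not been ruled out that, for every large $q$, the reduced classes modulo $q$ eventually line up in one order and stay in it.

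We show that there is a family of races on which real zeros have no effect, and we solve the three problems above for all of them. Every result in this paper is unconditional.

\begin{thma} Let $a,b$ be distinct residue classes modulo $q$ with $ab\equiv 1 \bmod q$. Then
$$\pi(x;q,a)-\pi(x;q,b)=\Omega_{\pm}\left(\frac{\sqrt{x}}{\log x}\right).$$
Moreover, if $\epsilon>0$ and $X$ is large in terms of $q$ and $\epsilon$, this difference changes sign $\gg_{q,\epsilon}\log X$ times in the interval $[X,X^{1+\epsilon}]$.
\end{thma}

Such pairs exist unless $q$ divides $24$, so we obtain information on the full race to every modulus. Since ties may occur, we use the following terminology.

\begin{defin} The \emph{standing} modulo $q$ at time $x$ is the family of signs $\sgn(\pi(x;q,a)-\pi(x;q,b))\in\{-1,0,1\}$, indexed by the pairs of reduced classes $a,b$. A standing is \emph{recurrent} if it occurs for arbitrarily large $x$.
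\end{defin}

\begin{thmb} Let $q\geq 3$, and let $\nu(q)$ be the number of solutions of $a^2\equiv 1 \bmod q$. There are at least $\max(3,\phi(q)-\nu(q)+1)$ recurrent standings modulo $q$. In particular the standing is not eventually constant. Furthermore, a class $a$ with $a^2\not\equiv 1 \bmod q$ can be neither permanently first nor permanently last.
\end{thmb}

One would of course like to remove the condition $ab\equiv 1$ from Theorem A. We do not do this, and the problems of Knapowski and Tur\'an remain open for general pairs. Ford and Konyagin \cite{FK1} showed that for every race with three competitors there is a hypothetical configuration of zeros which forbids one of the orderings. Our next result, together with Theorem A, determines the two-way races for which such an obstruction exists.

\begin{defin} Let $\chi_1$ be a non-principal character modulo $q$. A real zero $\beta$ of $L(s,\chi_1)$ is \emph{dominant} if there is a number $\beta'$ with $1/2\leq\beta'<\beta$ such that the only zeros of the $L$-functions modulo $q$ in $\re s>\beta'$ are those of $L(s,\chi_1)$ and $L(s,\overline{\chi}_1)$ at $s=\beta$.
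\end{defin}

\begin{thmc} Let $a,b$ be distinct reduced classes with $ab\not\equiv 1 \bmod q$. There is a non-principal character $\chi_1$ modulo $q$ with the following property. If $L(s,\chi_1)$ has a dominant real zero, then one of the classes $a,b$ is strictly ahead of the other for all large $x$.
\end{thmc}

Thus Theorem A cannot be extended to any further pair without excluding some configuration of zeros.

Our starting point is that when $ab\equiv 1$, conjugate characters enter the Dirichlet series of the race with opposite coefficients. Now $L(s,\chi)$ and $L(s,\overline{\chi})$ have the same real zeros, the same conductor and the same gamma factor, and all of these cancel. What remains is a Dirichlet series which is regular on the real axis and is invariant under $s\mapsto 1-s$. With Landau's oscillation theorem, the first property already yields sign changes, as in \cite{Kat}. The second property shows that a smoothed sum over the zeros is an odd function of $\log x$, and this allows us to bound the oscillations in both directions in terms of a single prime.

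Several of the tools are classical. The cancellation of gamma factors in a difference of explicit formulas goes back to A. P. Guinand \cite{Gu}. The idea of evaluating a sum over zeros at small arguments, and transporting the result by almost periodicity, is due to Stark \cite{St} and J. Kaczorowski \cite{Ka2}. For the count of sign changes we follow the principle, used by G. P\'olya \cite{Po} and Kaczorowski \cite{Ka1} for the remainder in the prime number theorem, of comparing it with the oscillation caused by one pair of singularities.

\section{Detailed statement of results}

By a \emph{weight} modulo $q$ we mean a function $t:(\mathbb{Z}/q\mathbb{Z})^{*}\to\mathbb{R}$ which is not identically zero and has sum $0$. We call $t$ \emph{skew} if
$$t(a^{-1})=-t(a)\quad\text{for all } a.$$
If $a\neq b$, the weight $\mathbf{1}_a-\mathbf{1}_b$ is skew exactly when $ab\equiv 1 \bmod q$. Put
$$\pi(x;t):=\sum_{\substack{p\leq x\\ p\nmid q}}t(p)\qquad\text{and}\qquad \kappa(t):=\max_{p\nmid q}\frac{|t(p)|\log p}{10\,p^{3/2}}.$$
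By Dirichlet's theorem $\kappa(t)>0$. Implied constants may depend on $q$, $t$ and the other fixed parameters, unless we say otherwise. Our main result is the following, and Theorem A is the case $t=\mathbf{1}_a-\mathbf{1}_b$.

\begin{Thm} Let $t$ be a skew weight modulo $q$ and let $\epsilon>0$. There is a constant $c=c(t,\epsilon)>0$ such that for every large $X$ one can find $N\geq c\log X$ and points
$X\leq x_0<x_1<\dots<x_N\leq X^{1+\epsilon}$
with
$$(-1)^j\pi(x_j;t)>\kappa(t)\frac{\sqrt{x_j}}{\log x_j}\qquad (0\leq j\leq N).$$
\end{Thm}

The least prime in a reduced class modulo $q$ is $\ll q^{11/2}$ with an absolute constant, by Heath-Brown's form of Linnik's theorem \cite{HB}. Also $(\log 2)/(10\cdot 2^{3/2})>1/41$. Hence we obtain

\begin{Cor} There is an absolute constant $c_1>0$ such that for all $q$ and all distinct classes $a,b$ with $ab\equiv 1\bmod q$,
$$\limsup_{x\to\infty}\frac{\pi(x;q,a)-\pi(x;q,b)}{\sqrt{x}/\log x}\geq c_1q^{-33/4}.$$
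If $q\geq 5$ is odd and $\{a,b\}=\{2,(q+1)/2\}$, the right hand side may be replaced by $1/41$.
\end{Cor}

\emph{Remark 1.} The constant $\kappa(t)$ involves no zeros. On the other hand, the constant $c$ given by our proof, and the point from which Theorem 1 holds, do depend on the zeros, and we do not bound them in terms of $q$.

\emph{Remark 2.} Ford, Konyagin and Y. Lamzouri \cite{FKL} showed that in any two-way race, certain hypothetical zeros would keep one class ahead on a set of density $1$. So one cannot add to Theorem A that both signs occur with positive density, without knowing more about the zeros.

Theorem 1 combines two sharper statements. To describe them, write
$$t=\sum_{\chi \bmod q}\hat t(\chi)\chi,\qquad \hat t(\chi)=\frac{1}{\phi(q)}\sum_{a}t(a)\overline{\chi}(a).$$
The principal character does not occur, and we omit it from all sums. Let $\chi^{*}$ be the primitive character inducing $\chi$, and define
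\begin{equation}\label{Z}
Z(s):=-\sum_{\chi}\hat t(\chi)\frac{L'}{L}(s,\chi^{*}).
\end{equation}
Let $\Theta(t)$ be the supremum of the real parts of the poles of $Z$. We shall see that for a skew weight there are poles, and that $1/2\leq\Theta(t)\leq 1$.

\begin{Thm} Let $t$ be a skew weight with $\Theta(t)=1/2$. There is a constant $A=A(t)>1$ such that for every large $X$ the interval $[X,AX]$ contains points $x_{+}$ and $x_{-}$ with
$$\pm\pi(x_{\pm};t)>\kappa(t)\frac{\sqrt{x_{\pm}}}{\log x_{\pm}}.$$
\end{Thm}

\begin{Thm} Let $t$ be a skew weight, and suppose that $1/2<\theta<\Theta(t)$. Let $0<\epsilon\leq 1$. For every large $X$ there are $N\gg\log X$ and points $X\leq x_0<\dots<x_N\leq X^{1+\epsilon}$ with
$$(-1)^j\pi(x_j;t)>x_j^{\theta}\qquad(0\leq j\leq N).$$
\end{Thm}

We do not assume in Theorem 3 that the supremum $\Theta(t)$ is attained. In the opposite direction we have the following result, which contains Theorem C. It extends the familiar example of a real character, given in \cite[Section 3.1]{FK2}.

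\begin{Thm} Let $t$ be a weight which is not skew. Then $\re\hat t(\chi_1)\neq 0$ for some non-principal character $\chi_1$. For any such $\chi_1$, if $L(s,\chi_1)$ has a dominant real zero $\beta$, then $\pi(x;t)\sim d\,x^{\beta}/\log x$ for some real $d\neq 0$.
\end{Thm}

The method is not restricted to abelian extensions. Let $K/\mathbb{Q}$ be a finite Galois extension with group $\mathcal{G}$, and let $\Fr_p$ be the Frobenius class of an unramified prime $p$. For a real class function $t$ on $\mathcal{G}$, define $\pi(x;t)$ and $\kappa(t)$ as above, with $t(\Fr_p)$ in place of $t(p)$ and with $p$ running over the unramified primes.

\begin{Thm} The conclusion of Theorem 1 holds for every non-zero real class function $t$ on $\mathcal{G}$ such that $t(g^{-1})=-t(g)$ for all $g$. In particular, if $C$ is a conjugacy class with $C\neq C^{-1}$, then
$$\#\{p\leq x:\Fr_p=C\}-\#\{p\leq x:\Fr_p=C^{-1}\}=\Omega_{\pm}\left(\frac{\sqrt{x}}{\log x}\right).$$
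\end{Thm}

This applies, for instance, to the two classes of $3$-cycles in any $A_4$-extension. Artin's holomorphy conjecture is not needed.

The paper is organized as follows. Section 3 collects the properties of $Z(s)$, and Section 4 turns them into an explicit formula. We prove Theorem 2 in Section 5, and Theorems 3 and 1 in Section 6. Section 7 contains the proofs of Theorem B and Theorem 4. Galois extensions are treated in Section 8.

\section{The Dirichlet series $Z(s)$}

In Sections 3 to 6, $t$ is a fixed skew weight. For $\re s>1$ we have $Z(s)=\sum_{n}c(n)n^{-s}$, where
$$c(n)=\Lambda(n)\sum_{\chi}\hat t(\chi)\chi^{*}(n).$$
Put
$$\Psi(x):=\sum_{n\leq x}c(n)\qquad\text{and}\qquad\Pi(x):=\sum_{2\leq n\leq x}\frac{c(n)}{\log n}.$$
We write $\rho=\beta+i\gamma$ for a pole of $Z$ and $r_{\rho}$ for the residue there. The next proposition contains everything that Sections 4 to 6 use about $t$.

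\begin{pro}\label{basic} The following statements hold.

i) The coefficients $c(n)$ are real, $c(n)\ll\Lambda(n)$, and $c(p)=t(p)\log p$ for $p\nmid q$.

ii) The function $Z$ is meromorphic on $\mathbb{C}$ and satisfies
\begin{equation}\label{FE}
Z(s)=Z(1-s).
\end{equation}
Its poles are simple and lie in the strip $0\leq\re s\leq 1$. None of them is real.

iii) For $T\geq 0$ we have $\sum_{T\leq|\gamma|\leq T+1}|r_{\rho}|\ll\log(T+2)$. There is a sequence $T_j\to\infty$ such that $Z(\sigma\pm iT_j)\ll\log^2T_j$ uniformly for $-1\leq\sigma\leq 2$.

iv) As $x\to\infty$ we have $\Pi(x)=\pi(x;t)+o(\sqrt{x}/\log x)$.
\end{pro}

\begin{proof}
Since $t$ is real, $\hat t(\overline{\chi})=\overline{\hat t(\chi)}$. Hence $c(n)$ is real, and the rest of i) is clear.

Since $t$ is skew, the substitution $a\mapsto a^{-1}$ gives
\begin{equation}\label{skew}
\hat t(\overline{\chi})=-\hat t(\chi).
\end{equation}
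Therefore
\begin{equation}\label{cancel}
\sum_{\chi}\hat t(\chi)w(\chi)=0\quad\text{whenever } w(\overline{\chi})=w(\chi)\text{ for all }\chi.
\end{equation}
Let $q_{\chi}$ be the conductor of $\chi$, and define $e_{\chi}\in\{0,1\}$ by $\chi(-1)=(-1)^{e_{\chi}}$. The function
$$\xi(s,\chi)=\left(\frac{q_{\chi}}{\pi}\right)^{(s+e_{\chi})/2}\Gamma\left(\frac{s+e_{\chi}}{2}\right)L(s,\chi^{*})$$
is entire, has all its zeros in $0<\re s<1$, and is a constant multiple of $\xi(1-s,\overline{\chi})$ (see \cite[Chapters 9 and 14]{Da}). The factor in front of $L(s,\chi^{*})$ is the same for $\chi$ and $\overline{\chi}$. So \eqref{cancel} gives
$$Z(s)=-\sum_{\chi}\hat t(\chi)\frac{\xi'}{\xi}(s,\chi).$$
This shows that the poles of $Z$ are simple and lie in the strip. By the functional equation and \eqref{skew},
$$Z(s)=\sum_{\chi}\hat t(\chi)\frac{\xi'}{\xi}(1-s,\overline{\chi})=\sum_{\chi}\hat t(\overline{\chi})\frac{\xi'}{\xi}(1-s,\chi)=Z(1-s).$$
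Now let $\beta$ be real, and let $m(\chi)$ be the order of $\xi(s,\chi)$ at $s=\beta$. Since $\overline{\xi(\overline{s},\chi)}=\xi(s,\overline{\chi})$, we have $m(\overline{\chi})=m(\chi)$. The residue of $Z$ at $\beta$ is $-\sum_{\chi}\hat t(\chi)m(\chi)$, and this vanishes by \eqref{cancel}. This proves ii).

Part iii) follows from two standard facts about each of the finitely many functions $L(s,\chi^{*})$ (see \cite[Chapter 16]{Da}). There are $O(\log(T+2))$ zeros in the critical strip with $T\leq|\gamma|\leq T+1$. Also, for $-1\leq\re s\leq 2$ and $|\im s|=T\geq 2$, the logarithmic derivative equals $O(\log T)$ plus the sum of $1/(s-\rho)$ over the zeros with $|\gamma-\im s|<1$. It suffices to choose $T_j\in[j,j+1]$ at distance $\gg 1/\log j$ from all the numbers $|\gamma|$.

Finally,
$$\Pi(x)=\pi(x;t)+\frac12\sum_{a}t(a^2)\pi(\sqrt{x};q,a)+O(x^{1/3}).$$
The substitution $a\mapsto a^{-1}$ shows that $\sum_a t(a^2)=0$. Hence iv) follows from the prime number theorem for arithmetic progressions.
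\end{proof}

\section{An odd explicit formula}

For real $u$ define
$$G(u):=\sum_{\rho}\frac{r_{\rho}}{\rho(\rho-1)}e^{(\rho-1/2)u}
\quad\text{and}\quad
S(u):=2\sum_{n\leq e^u}\frac{c(n)}{\sqrt{n}}\sinh\left(\frac{u-\log n}{2}\right).$$
By parts ii) and iii) of Proposition \ref{basic}, the first series converges absolutely. Note that $S(u)=0$ for $u\leq\log 2$.

\begin{pro}\label{explicit} For all real $u$ we have
\begin{equation}\label{EF}
G(u)=S(u)-S(-u)-2Z(1)\sinh(u/2).
\end{equation}
In particular $G$ is real valued and odd. Moreover, for $u\geq 0$,
\begin{equation}\label{EF2}
e^{-u/2}G(u)=\int_0^u\big(\Psi(e^v)-Z(1)\big)e^{-v}\,dv.
\end{equation}
\end{pro}

\begin{proof}
For $y>0$ we have
$$\frac{1}{2\pi i}\int_{2-i\infty}^{2+i\infty}\frac{y^s}{s(s-1)}\,ds=\max(y-1,0).$$
Integrating termwise, we get
\begin{equation}\label{Perron}
\frac{1}{2\pi i}\int_{2-i\infty}^{2+i\infty}Z(s)\frac{e^{(s-1/2)u}}{s(s-1)}\,ds=e^{-u/2}\sum_{n\leq e^u}c(n)\left(\frac{e^u}{n}-1\right)=S(u).
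\end{equation}
Move the line of integration to $\re s=-1$, crossing the strip at the heights $\pm T_j$. The horizontal segments contribute $O_u(T_j^{-2}\log^2T_j)$, which tends to $0$. The poles of $Z$ contribute $G(u)$. Since $Z$ is regular at $0$ and $1$ and $Z(0)=Z(1)$, these two points contribute $Z(1)(e^{u/2}-e^{-u/2})$. By \eqref{FE}, the substitution $s\mapsto 1-s$ turns the integral on $\re s=-1$ into the integral \eqref{Perron} with $-u$ in place of $u$, which is $S(-u)$. This proves \eqref{EF}. The number $Z(1)$ is real because the $c(n)$ are.

For $u\geq 0$, formulas \eqref{EF} and \eqref{Perron} give
$$e^{-u/2}G(u)=\sum_{n\leq e^u}c(n)\left(\frac1n-e^{-u}\right)-Z(1)(1-e^{-u}),$$
which is \eqref{EF2}.
\end{proof}

Formula \eqref{EF} involves the unknown number $Z(1)$ and all the prime powers up to $e^u$. A second difference removes everything except one prime.

\begin{lem}\label{size} We have $\sup_{u\in\mathbb{R}}|G(u)|>2\kappa(t)$.
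\end{lem}

\begin{proof}
Let $p$ be a prime at which the maximum defining $\kappa(t)$ is attained. Put $u=\log p$ and $h=\log(1+1/p)$, and for a function $F$ write
$$\mathcal{D}F:=F(u+h)+F(u-h)-2\cosh(h/2)F(u).$$
Then $\mathcal{D}F=0$ if $F(v)$ is a linear combination of $e^{v/2}$ and $e^{-v/2}$ on $[u-h,u+h]$. We have $u+h=\log(p+1)$ and $u-h>\log(p-1)\geq 0$. So on this interval $S(-v)$ vanishes, as do the terms of $S(v)$ with $n>p$. The terms with $n<p$, and the term $2Z(1)\sinh(v/2)$, are annihilated by $\mathcal{D}$. The term $n=p$ vanishes at $u-h$ and at $u$. Thus \eqref{EF} yields
$$\mathcal{D}G=2\sinh(h/2)\frac{t(p)\log p}{\sqrt{p}}.$$
On the other hand $|\mathcal{D}G|\leq(2+2\cosh(h/2))\sup|G|$. The lemma follows, since
$$\frac{\sinh(h/2)}{1+\cosh(h/2)}=\frac{e^{h/2}-1}{e^{h/2}+1}=\frac{1}{(\sqrt{p}+\sqrt{p+1})^2}>\frac{1}{4p+2}\geq\frac{1}{5p}.$$
\end{proof}

In particular $G$ is not identically zero, so $Z$ has a pole. By \eqref{FE} we deduce that $\Theta(t)\geq 1/2$, with equality if and only if all poles lie on the critical line.

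\section{Poles on the critical line}

Suppose that $\Theta(t)=1/2$. Then
$$G(u)=-\sum_{\rho}\frac{r_{\rho}}{\frac14+\gamma^2}e^{i\gamma u}$$
is an absolutely convergent trigonometric series. Hence $G$ is bounded and uniformly almost periodic. Put
$$E(u):=e^{-u/2}\big(\Psi(e^u)-Z(1)\big).$$

\begin{lem}\label{convert} If $\Theta(t)=1/2$, then $ue^{-u/2}\pi(e^u;t)=E(u)+o(1)$ as $u\to\infty$.
\end{lem}

\begin{proof}
By partial summation,
$$\Pi(e^u)=\frac{\Psi(e^u)}{u}+\int_{\log 2}^u\frac{\Psi(e^v)}{v^2}\,dv.$$
By \eqref{EF2} and an integration by parts,
$$\int_{\log 2}^u\frac{\Psi(e^v)-Z(1)}{v^2}\,dv=\left[\frac{e^{v/2}G(v)}{v^2}\right]_{\log 2}^{u}-\int_{\log 2}^ue^{v/2}G(v)\left(\frac{1}{v^2}-\frac{2}{v^3}\right)dv.$$
As $G$ is bounded, this is $O(e^{u/2}/u^2)$. Hence $ue^{-u/2}\Pi(e^u)=E(u)+O(1/u)$, and we conclude by part iv) of Proposition \ref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
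Let $M=\sup|G|$. By Lemma \ref{size} we can choose $\delta>0$ with $M-3\delta>2\kappa(t)$. Choose also $V>0$ with $Me^{-V/2}<\delta$. For $u\geq 0$, formula \eqref{EF2} gives
\begin{equation}\label{avg}
\int_0^VE(u+v)e^{-v/2}\,dv=e^{-V/2}G(u+V)-G(u).
\end{equation}

Since $G$ is odd, it takes both a value below $-M+\delta$ and a value above $M-\delta$. By almost periodicity there is a number $H$ such that every interval $[U,U+H]$ contains points $u_{+}$ and $u_{-}$ with
$$G(u_{+})<-M+2\delta\qquad\text{and}\qquad G(u_{-})>M-2\delta.$$
Take $U=\log X$. Then \eqref{avg} implies that
$$\pm\int_0^VE(u_{\pm}+v)e^{-v/2}\,dv>M-3\delta.$$
As $\int_0^Ve^{-v/2}dv<2$, there are $v_{\pm}\in[0,V]$ with $\pm E(u_{\pm}+v_{\pm})>(M-3\delta)/2$. This bound is independent of $X$ and exceeds $\kappa(t)$. The theorem now follows from Lemma \ref{convert}, with $x_{\pm}=\exp(u_{\pm}+v_{\pm})$ and $A=e^{H+V}$.
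\end{proof}

\section{Poles off the critical line}

When $\Theta(t)>1/2$ there need not be a pole of largest real part. We work instead with the pole nearest to a large real number. For integers $m\geq 0$ and real $\sigma\geq 2$ put
$$I_m(\sigma):=\frac{1}{m!}\int_0^{\infty}\Pi(e^u)u^me^{-\sigma u}\,du.$$
The integral converges since $\Pi(x)\ll x$.

\begin{pro}\label{moment} Let $1/2<\theta<\Theta(t)$ and $B\geq 3$. There exist a pole $\rho_0=\beta_0+i\gamma_0$ with $\gamma_0>0$, and real numbers $\sigma_0\geq B$, $0<\delta\leq 1$ and $R>0$, with the following properties. For all $\sigma\in J:=[\sigma_0-\delta,\sigma_0+\delta]$ we have
\begin{equation}\label{R}
|\sigma-\rho_0|<R<\sigma-\theta,
\end{equation}
and uniformly for $\sigma\in J$ and $m\geq 1$,
\begin{equation}\label{Im}
I_m(\sigma)=\frac{2}{m}\re\frac{r_{\rho_0}}{\rho_0(\sigma-\rho_0)^m}+O\left(\frac{1}{m^2|\sigma-\rho_0|^m}\right).
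\end{equation}
\end{pro}

\begin{proof}
The poles of $Z$ are non-real and come in conjugate pairs, with conjugate residues. Fix a pole $\rho_1$ with $\re\rho_1>\theta$. Then $|\sigma-\rho_1|<\sigma-\theta$ for all large real $\sigma$. At most one real number is equidistant from two given distinct points of the upper half-plane, and there are only countably many poles. So we can choose a large $\sigma_0\geq B$ for which there is a unique nearest pole $\rho_0$ in the upper half-plane, and $|\sigma_0-\rho_0|<\sigma_0-\theta$.

Take $R$ slightly larger than $|\sigma_0-\rho_0|$, and then take $\delta$ small. For every $\sigma\in J$ the inequalities \eqref{R} hold, and the only poles in the disc $|s-\sigma|\leq R$ are $\rho_0$ and $\overline{\rho}_0$. Since $J$ is compact, we have uniformly on $J$ that
\begin{equation}\label{small}
R^{-m}\ll m^{-2}|\sigma-\rho_0|^{-m}.
\end{equation}

Write $r=r_{\rho_0}$ and $w=\sigma-\rho_0$. The function $Z(s)-r/(s-\rho_0)-\overline{r}/(s-\overline{\rho}_0)$ is holomorphic and bounded on the union of these discs. By Cauchy's inequality, for $j\geq 1$,
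\begin{equation}\label{bj}
b_j:=\frac{(-1)^{j-1}}{(j-1)!}Z^{(j-1)}(\sigma)=2\re(rw^{-j})+O(R^{-j}).
\end{equation}
Integration by parts gives
$$\sigma I_j(\sigma)-I_{j-1}(\sigma)=\frac{1}{j!}\int_0^{\infty}u^je^{-\sigma u}\,d\Pi(e^u)=\frac{1}{j!}\sum_{n\geq 2}\frac{c(n)(\log n)^{j-1}}{n^{\sigma}}=\frac{b_j}{j}.$$
Solving this recurrence, we obtain
$$I_m(\sigma)=\frac{I_0(\sigma)}{\sigma^m}+\sum_{k=0}^{m-1}\frac{b_{m-k}}{(m-k)\sigma^{k+1}}.$$
On $J$ the ratios $|w|/\sigma<R/\sigma$ are bounded by a constant less than $1$. So the first term, and the error terms from \eqref{bj}, contribute $O(R^{-m})$ in total. Thus
$$I_m(\sigma)=\frac{2}{m}\re\left(\frac{r}{\sigma w^m}\sum_{k=0}^{m-1}\frac{m}{m-k}\left(\frac{w}{\sigma}\right)^k\right)+O(R^{-m}).$$
For $0\leq k\leq m-1$ we have $0\leq m/(m-k)-1\leq k(k+1)/m$. Hence the inner sum equals
$$\frac{1}{1-w/\sigma}+O\left(\frac1m\right)=\frac{\sigma}{\rho_0}+O\left(\frac1m\right).$$
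Together with \eqref{small} this gives \eqref{Im}.
\end{proof}

We also need Laguerre's form of the rule of signs (see \cite[Part V]{PS}), whose short proof we recall.

\begin{lem}\label{signs} Let $f$ be a real step function with compact support in $(0,\infty)$, and let $m\geq 0$. Suppose that $F(\sigma)=\int_0^{\infty} f(u)u^me^{-\sigma u}\,du$ takes non-zero values of alternating signs at $N+1$ increasing real points. Then the same is true of $f$.
\end{lem}

\begin{proof}
The function $f$ is non-zero on some interval. Let $k$ be the number of sign changes in the sequence of non-zero values that $f$ takes on its successive steps. There are $v_1,\dots,v_k$ such that $f(u)\prod_{j}(v_j-u)$ has one sign wherever it is non-zero, apart from finitely many points. Hence
$$\prod_{j=1}^k\left(\frac{d}{d\sigma}+v_j\right)F(\sigma)=\int_0^{\infty} f(u)\prod_{j=1}^k(v_j-u)\,u^me^{-\sigma u}\,du$$
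has no real zero. Since $F'+vF=e^{-v\sigma}(e^{v\sigma}F)'$, Rolle's theorem shows that each of the $k$ operators lowers the number of distinct real zeros by at most one. As $F$ has at least $N$ real zeros, $k\geq N$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Apply Proposition \ref{moment} with $B=200/\epsilon^2$. Put
$$U=\log X\qquad\text{and}\qquad m=\lfloor(1+\epsilon/2)\sigma_0U\rfloor,$$
and define the step function
$$f(u):=\begin{cases}\pi(e^u;t)&\text{if } U\leq u\leq(1+\epsilon)U\text{ and }|\pi(e^u;t)|>e^{\theta u},\\ 0&\text{otherwise.}\end{cases}$$
We claim that uniformly for $\sigma\in J$,
\begin{equation}\label{trunc}
\frac{1}{m!}\int_0^{\infty}f(u)u^me^{-\sigma u}\,du=I_m(\sigma)+O(R^{-m}).
\end{equation}

For $U\leq u\leq(1+\epsilon)U$, part iv) of Proposition \ref{basic} gives $\Pi(e^u)-f(u)\ll e^{\theta u}$. By \eqref{R}, this range contributes $\ll(\sigma-\theta)^{-m-1}\ll R^{-m}$ to the error in \eqref{trunc}.

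For the remaining $u$ we use the bound $\Pi(e^u)\ll e^u$ and substitute $v=(\sigma-1)u$. If $u<U$ and $X$ is large, then
$$v<\sigma_0U\leq\frac{m+1}{1+\epsilon/2}\leq\left(1-\frac{\epsilon}{5}\right)m.$$
If $u>(1+\epsilon)U$, then
$$v>(\sigma_0-2)(1+\epsilon)U\geq\left(1-\frac{\epsilon^2}{100}\right)\frac{1+\epsilon}{1+\epsilon/2}\,m\geq\left(1+\frac{\epsilon}{5}\right)m.$$
For $|z|\leq 1/2$ we have
$$\frac{1}{m!}\int_0^{\infty}e^{z(v-m)}v^me^{-v}\,dv=e^{-zm}(1-z)^{-m-1}\leq 2e^{z^2m}.$$
Taking $z=\pm\epsilon/10$, we see that the remaining $u$ contribute
$$\ll\frac{1}{(\sigma-1)^{m+1}m!}\int_{\substack{v>0\\ |v-m|\geq\epsilon m/5}}v^me^{-v}\,dv\ll\frac{e^{-\epsilon^2m/100}}{(\sigma-1)^{m}}.$$
Since $\sigma-1\geq 100/\epsilon^2$, we have $\sigma/(\sigma-1)\leq e^{\epsilon^2/100}$. So the last expression is at most $\sigma^{-m}\leq R^{-m}$, and \eqref{trunc} is proved.

Let $\vartheta(\sigma)=\arctan(\gamma_0/(\sigma-\beta_0))$, so that $\sigma-\rho_0=|\sigma-\rho_0|e^{-i\vartheta(\sigma)}$. Combining \eqref{Im}, \eqref{small} and \eqref{trunc}, we get
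$$\frac{m|\sigma-\rho_0|^m}{2\cdot m!}\int_0^{\infty}f(u)u^me^{-\sigma u}\,du=\re\left(\frac{r_{\rho_0}}{\rho_0}e^{im\vartheta(\sigma)}\right)+O\left(\frac1m\right).$$
Because $\gamma_0>0$, the function $\vartheta$ is strictly decreasing on $J$. Its range is an interval of some length $\ell>0$ which does not depend on $X$. Hence the main term takes the values $\pm|r_{\rho_0}/\rho_0|$, with alternating signs, at $\ell m/\pi-1$ or more points of $J$. For large $X$ the integral has the same signs at these points.

By Lemma \ref{signs}, the function $f$ takes non-zero values of alternating signs at $\gg m\gg\log X$ points. After discarding the first point if necessary, the first sign is positive. The theorem follows from the definition of $f$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
We may assume that $\epsilon\leq 1$. If $\Theta(t)>1/2$, apply Theorem 3 with any $\theta\in(1/2,\Theta(t))$, and note that $x^{\theta}>\kappa(t)\sqrt{x}/\log x$ for large $x$. If $\Theta(t)=1/2$, apply Theorem 2 to each of the intervals $[A^jX,A^{j+1}X]$ with $0\leq j\leq\epsilon\log X/\log A-1$, choosing in the $j$-th interval a point where the sign is $(-1)^j$.
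\end{proof}

\section{Recurrent standings and dominant real zeros}

The proof of Theorem B rests on the fact that a prime advances only one competitor.

\begin{proof}[Proof of Theorem B]
The last assertion follows from Theorem A applied to $a$ and $a^{-1}$.

Put $k=(\phi(q)-\nu(q))/2$, and suppose first that $k\geq 1$. The reduced classes with $a^2\not\equiv 1$ form $k$ disjoint pairs $\{a_i,a_i^{-1}\}$. For a positive integer $n$ let $\mathbf{v}(n)\in\{-1,0,1\}^k$ be the vector with coordinates
$$v_i(n)=\sgn\big(\pi(n;q,a_i)-\pi(n;q,a_i^{-1})\big).$$
There are finitely many possible standings, so there is an $n_0$ such that the standing at every $n\geq n_0$ is recurrent. When $n$ increases by $1$, at most one of the $k$ differences changes, and it changes by $1$. By Theorem A, each coordinate therefore takes all three values for $n>n_0$.

For each of the $2k$ pairs $(i,e)$ with $e\in\{-1,0,1\}$ and $e\neq v_i(n_0)$, let $n(i,e)$ be the least $n>n_0$ with $v_i(n)=e$. These $2k$ integers are distinct, since only one coordinate changes at a time. At each of them, $\mathbf{v}(n)$ differs from all of $\mathbf{v}(n_0),\dots,\mathbf{v}(n-1)$. Hence $\mathbf{v}(n)$ takes at least $2k+1$ values for $n\geq n_0$. As the standing determines $\mathbf{v}(n)$, there are at least $2k+1\geq 3$ recurrent standings.

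If $k=0$ then $q$ divides $24$, and Haselgrove's condition holds by \cite{Ru}. By the theorem of Knapowski and Tur\'an quoted in the introduction (see \cite[Theorem 3.1]{FK2}), the difference $\pi(x;q,1)-\pi(x;q,-1)$ changes sign infinitely often. This gives three recurrent standings.
\end{proof}

\begin{proof}[Proof of Theorem 4]
The coefficient of $\chi$ in the function $a\mapsto t(a)+t(a^{-1})$ is $\hat t(\chi)+\hat t(\overline{\chi})=2\re\hat t(\chi)$. This function has sum $0$ and is not identically zero. So $\re\hat t(\chi_1)\neq 0$ for some non-principal $\chi_1$.

Suppose that $\beta$ is a dominant real zero of $L(s,\chi_1)$, of multiplicity $\mu$, and let $\beta'$ be as in Definition 2. The explicit formula \cite[Chapter 19]{Da}, truncated at height $x$, gives for non-principal $\chi$
$$\sum_{p\leq x}\chi(p)\log p=\begin{cases}-\mu x^{\beta}/\beta+O(x^{\beta'}\log^2x)&\text{if }\chi\in\{\chi_1,\overline{\chi}_1\},\\ O(x^{\beta'}\log^2x)&\text{otherwise.}\end{cases}$$
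Multiplying by $\hat t(\chi)$ and summing, we get
$$\sum_{\substack{p\leq x\\ p\nmid q}}t(p)\log p=d\,x^{\beta}+O(x^{\beta'}\log^2x),\qquad d=-\frac{\mu}{\beta}\sum_{\chi\in\{\chi_1,\overline{\chi}_1\}}\hat t(\chi).$$
The last sum is $\re\hat t(\chi_1)$ or $2\re\hat t(\chi_1)$, according as $\chi_1$ is real or not. So $d$ is real and non-zero, and the theorem follows by partial summation.
\end{proof}

\section{Races in Galois extensions}

Let $K$, $\mathcal{G}$ and $t$ be as in Theorem 5. Write $t=\sum_{\chi}\hat t(\chi)\chi$, where $\chi$ now runs over the irreducible characters of $\mathcal{G}$. Define $Z(s)$ by \eqref{Z}, with the Artin $L$-function $L(s,\chi)$ in place of $L(s,\chi^{*})$, and define $c(n)$, $\Psi$ and $\Pi$ from its Dirichlet series as before.

We use the following facts, for which see \cite[Chapter VII]{Ne}. The completed function $\xi(s,\chi)$ is the product of $L(s,\chi)$ with a power of the Artin conductor and with gamma factors, and these factors are the same for $\chi$ and $\overline{\chi}$. By Brauer's theorem, $L(s,\chi)$ is a finite product of integral powers of Hecke $L$-functions, and $\xi(s,\chi)$ is the corresponding product of their completions. In particular $\xi(s,\chi)$ is meromorphic, its zeros and poles lie in $0\leq\re s\leq 1$, and it is a constant multiple of $\xi(1-s,\overline{\chi})$.

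\begin{proof}[Proof of Theorem 5]
Sections 4 to 6 use only Proposition \ref{basic} and the fact that $\kappa(t)>0$, which here follows from Chebotarev's density theorem. So it suffices to verify that proposition, reading $t(\Fr_p)$ for $t(p)$ and ``$p$ unramified'' for $p\nmid q$.

Let $\mathcal{I}$ be an inertia group above $p$, and let $\varphi$ be a corresponding Frobenius element. The Euler product gives
$$c(p^k)=\frac{\log p}{|\mathcal{I}|}\sum_{g\in\mathcal{I}}t(\varphi^kg),$$
and $c(n)=0$ if $n$ is not a prime power. This proves i).

Since $\chi(g^{-1})=\overline{\chi}(g)$, the relations \eqref{skew} and \eqref{cancel} remain valid. We also have $\overline{\xi(\overline{s},\chi)}=\xi(s,\overline{\chi})$. The proof of ii) therefore applies without change. The orders $m(\chi)$ might now be negative, but their signs were not used.

The function $Z$ is a finite linear combination of logarithmic derivatives of Hecke $L$-functions. The two facts used in the proof of iii) hold for these functions in the range $1/2\leq\re s\leq 2$, by \cite[Proposition 5.7]{IK}. The bound for $Z$ in the range $-1\leq\re s\leq 1/2$ then follows from \eqref{FE}.

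Finally,
$$\Pi(x)=\pi(x;t)+\frac12\sum_{\substack{p\leq\sqrt{x}\\ p\text{ unramified}}}t(\Fr_p^2)+O(x^{1/3}).$$
The class function $g\mapsto t(g^2)$ changes sign under $g\mapsto g^{-1}$, so its mean over $\mathcal{G}$ is $0$. By Chebotarev's theorem the sum is $o(\sqrt{x}/\log x)$, which proves iv).

The last assertion of the theorem is the case $t=\mathbf{1}_C-\mathbf{1}_{C^{-1}}$.
\end{proof}

\end{document}
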